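# Induction of tensor C\*-categories to II₁ factors with property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** A II₁ factor with property (T) has a countable fundamental group, and its subfactors have only countably many indices. We ask which countable sets can be found inside these invariants, and show that rigidity imposes no further restriction.

Our main theorem states that a countably generated tensor C\*-category of finite index bimodules over a separable II₁ factor $P$ can be induced, fully and faithfully, to a factor $M\supset P$ with property (T). Consequently every standard $\lambda$-lattice, and every value of the Jones index, occurs for subfactors with property (T). Moreover, every countable subgroup of $\mathbb R_+^*$ lies in the fundamental group of such a factor. The factor $M$ is generated by a representation of one fixed Kazhdan group, obtained by solving equations for free unitaries on a CAT(0) triangle complex.

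**Contents.** 1 Introduction. 2 Notation and Preliminaries. 3 Extensions and the induction functor. 4 Main results. 5 Free unitaries over an extension. 6 A triangle complex. 7 An invariant field of unitaries. 8 Generation by a Kazhdan group. 9 Appendix.

## 1 Introduction

By a theorem of Connes, a II₁ factor with property (T) has a countable fundamental group [Co, CJ]. Pimsner and Popa proved that the set of indices of its subfactors is countable as well [PP]. These theorems do not tell which numbers can occur. For factors of Kazhdan groups, the question about the index goes back to de la Harpe [H].

Several computations are known. There are property (T) factors with trivial fundamental group [CDHK], and others with a prescribed outer automorphism group [CIOS]. Chifan and Lim found property (T) group factors whose index set consists of the positive integers [CL]. We know of no earlier property (T) factor having an irreducible subfactor of non-integer index, or a non-trivial fundamental group.

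Without rigidity the picture is different. Every standard $\lambda$-lattice and every countably generated tensor C\*-category with conjugates can be realized over $L(\mathbb F_\infty)$ [PS, BHP]. See [P3] for the way the set of indices depends on the factor.

The result closest to ours is due to Chifan, Drimbe and Ioana: every separable II₁ factor $P$ embeds into a factor $M$ with property (T) [CDI]. Such an embedding need not extend any bimodule of $P$. We show that it can be chosen to extend any countably generated category of finite index bimodules, without creating new intertwiners, Theorem 4.1. The statements on categories, indices and fundamental groups follow, Corollaries 4.2–4.4.

Our induction functor resembles that of Pinzari and Roberts [PR]. They represent a tensor C\*-category by bimodules over a larger algebra. As right modules these are simply projective, and the structure is carried by a twisted left action. Fullness reduces to a statement about fixed and central vectors. Our bimodules have a similar form, with $M$ in place of the ergodic algebra.

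The difficulty is a circularity. To give $M$ property (T), we want it to be generated by a Kazhdan group $\Lambda$. To let $M$ act on the left of the induced modules, the matrix coefficients of the action of $\Lambda$ must again lie in the algebra generated by $\Lambda$. Enlarging the algebra for one purpose destroys the other. We impose both requirements at once, as equations attached to the cells of a complex. Non-positive curvature allows the equations to be solved one cell at a time, and freeness makes the solution independent of the order, Theorem 7.2.

Several ingredients have known sources. Section 5 is a form of Popa's amalgamated free product construction [P1, P2]. Forcing a subgroup to be normal by extra relators is the idea of Rips [R], combined with property (T) by Ollivier and Wise [OW]. Our elimination of cells is related to the Cohen–Lyndon theorem [CoL], which also underlies [CIOS, CDI]. The proof of property (T) for $\Lambda$ uses Garland's method, as in [BS, Z].

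The paper is organized as follows. Sect. 2 fixes notation, Sect. 3 introduces the induction functor, and Sect. 4 states the results. Sections 5 and 6 prepare the algebraic and geometric tools, which are combined in Sect. 7. The proofs are completed in Sect. 8. The appendix contains the spectral estimate for $\Lambda$.

## 2 Notation and Preliminaries

*2.1. Bimodules and homomorphisms.* Let $P$ be a II₁ factor with separable predual and trace $\tau$. We write $\mathrm{Bim}(P)$ for the tensor C\*-category of bimodules with finite left and right dimension. A tensor C\*-category with conjugates and irreducible unit is *countably generated* if it has countably many classes of irreducible objects. The unnormalized trace on matrices over a tracial algebra is denoted by $\mathrm{Tr}$.

A $P$-bimodule $Z$ of finite right dimension $d\le n$ has the form $\rho(1)L^2(P)^n$. The left action is a normal \*-homomorphism $\rho:P\to M_n(P)$, not necessarily unital, with $\mathrm{Tr}\circ\rho=d\tau$. We apply $\rho$ entrywise to rectangular matrices. The iterate $\rho^k:P\to M_{n^k}(P)$ then describes $Z^{\otimes k}$, and the bimodule maps are
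$$(\rho^k,\rho^l)=\{T\in\rho^l(1)M_{n^l,n^k}(P)\rho^k(1):\ T\rho^k(a)=\rho^l(a)T,\ a\in P\}.$$
Tensoring with $1_Z$ is given by
$$T\otimes 1_Z=\rho(T),\qquad 1_Z\otimes T=(1_n\otimes T)\rho^{k+1}(1).\tag{2.1}$$

An *object* is a pair $X=(k,q_X)$, where $q_X$ is a projection in $(\rho^k,\rho^k)$. The unit object is $\iota=(0,1)$, and $XZ$ denotes $(k+1,\rho(q_X))$. For $Y=(l,q_Y)$ we put $(X,Y)=q_Y(\rho^k,\rho^l)q_X$.

We always assume that every $Z^{\otimes k}$ is a finite or countable direct sum of irreducible bimodules. We do not assume that $Z$ has finite left dimension.

*2.2. Property (T).* A II₁ factor $M$ has property (T) if there are a finite set $F\subset M$ and $\delta>0$ with the following property [CJ]: every $M$-bimodule containing a unit vector $\xi$ with $\|x\xi-\xi x\|<\delta$ for $x\in F$ contains a non-zero central vector.

If $M$ is generated by a unitary representation $\pi$ of a Kazhdan group, then $M$ has property (T). Indeed, a vector invariant under $\xi\mapsto\pi(g)\xi\pi(g)^*$ is central.

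*2.3. Bimodules over $L(\mathbb F_\infty)$.* The corollaries use two realization theorems.

- Every countably generated tensor C\*-category with conjugates and irreducible unit is equivalent to a full subcategory of $\mathrm{Bim}(L(\mathbb F_\infty))$ [BHP].
- Every standard $\lambda$-lattice in the sense of [P2] is the standard invariant of an extremal inclusion of two factors isomorphic to $L(\mathbb F_\infty)$ [PS].

*2.4. Triangle complexes.* Consider a finite complex built from Euclidean equilateral triangles. If no vertex link contains an injective loop with fewer than six edges, its universal cover is CAT(0) [BH, II.4.1, II.5.2, II.5.6].

In a CAT(0) space, local geodesics are geodesics and geodesics are unique. Give the edges of a link length $\pi/3$. The angle between two geodesics issuing from a vertex is the minimum of $\pi$ and the distance between their directions in the link. If $o,c'\ne c$ and $\angle_c(o,c')\ge\pi/2$, then $\mathrm{dist}(o,c')>\mathrm{dist}(o,c)$.

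## 3 Extensions and the induction functor

In this section $(P,\rho)$ is as in subsect. 2.1.

*Definition.* An *extension* of $(P,\rho)$ is a von Neumann algebra $A\supset P$, with a faithful normal tracial state $\tau$ and a normal \*-homomorphism $\rho:A\to M_n(A)$ extending the given one, such that for $a\in A$,
$$\mathrm{Tr}\,\rho(a)=d\,\tau(a),\tag{3.1}$$
$$T\rho^k(a)=\rho^l(a)T,\qquad T\in(\rho^k,\rho^l).\tag{3.2}$$

Isomorphisms of extensions are required to fix $P$ pointwise and to preserve $\tau$ and $\rho$. The entries of the matrices $\rho^k(a)$, $k\ge0$, are the *coefficients* of $a$. The subextension *generated* by a family is the von Neumann algebra generated by $P$ and the coefficients of its members.

The *law* of a family of unitaries over a subextension $D$ is the collection of traces of all monomials in elements of $D$ and coefficients of the unitaries and their adjoints. If $D$ is not mentioned, it is $P$. Families with the same law generate canonically isomorphic extensions.

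For objects $X=(k,q_X)$ and $Y=(l,q_Y)$, set
$$A(X,Y)=q_YM_{n^l,n^k}(A)q_X,\qquad \rho_X(a)=q_X\rho^k(a).$$
We call $A$ *irreducible* if every $T\in A(X,Y)$ with $T\rho_X(a)=\rho_Y(a)T$ for all $a\in P$ belongs to $(X,Y)$. Taking $X=Y=\iota$ shows that $A$ is then a factor.

Subextensions of an irreducible extension are irreducible. So is the closure of an increasing union of irreducible extensions, as one sees by applying the conditional expectations to $T$.

Every extension defines an *induction functor*
$$\mathrm{Ind}(X)=q_XL^2(A)^{n^k},$$
where $A$ acts on the left through $\rho_X$. As a $P$–$A$ bimodule this is $X\otimes_PL^2(A)$. By (3.2), the arrows in $(X,Y)$ are $A$-bimodule maps. The formulas (2.1) hold over $A$ as well, so $\mathrm{Ind}$ is a faithful tensor \*-functor. It preserves the right dimension $\mathrm{Tr}(q_X)$.

**3.1. Proposition** *Let $A$ be an irreducible extension and $\Gamma$ a countable subgroup of its automorphism group. Then $M=A\rtimes\Gamma$ is an extension and a II₁ factor, and its induction functor is full.*

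*Proof* The canonical unitaries $\lambda_b$, $b\in\Gamma$, commute with $P$. Hence $\rho(a\lambda_b)=\rho(a)\lambda_b$ defines a \*-homomorphism on the algebraic crossed product satisfying (3.1) and (3.2). By (3.1) it extends normally to $M$.

Let $T\in M(X,Y)$ intertwine the left actions of $M$, with Fourier expansion $T=\sum_bT_b\lambda_b$. Then
$$T_b\,\rho_X(b(a))=\rho_Y(a)\,T_b,\qquad a\in A.$$
Taking $a\in P$ gives $T_b\in(X,Y)$. By (3.2), it follows that $T_b\,\rho_X(b(a)-a)=0$ for all $a\in A$.

If $T_b\neq0$, then $z\mapsto\mathrm{Tr}(T_b^*T_b\,\rho_X(z))$ is a non-zero normal trace on the factor $A$, hence faithful. Thus $b(a)=a$ for all $a$, that is, $b=1$. So $T\in(X,Y)$. The case $X=Y=\iota$ shows that $M$ is a factor. ∎

## 4 Main results

We now state the results. They will be proved in Sect. 8.

**4.1. Theorem** *Let $P$ be a II₁ factor with separable predual, and let $\mathcal C\subset\mathrm{Bim}(P)$ be a countably generated full tensor C\*-subcategory with conjugates. There is a II₁ factor $M\supset P$ with property (T) such that:*

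a) *for $X\in\mathcal C$, the left action of $P$ on $\mathrm{Ind}(X)=X\otimes_PL^2(M)$ extends to $M$;*

b) *with these actions, $\mathrm{Ind}:\mathcal C\to\mathrm{Bim}(M)$ is a full and faithful tensor \*-functor preserving left and right dimensions;*

c) *$M$ is generated by a unitary representation of a Kazhdan group $\Lambda$, which depends neither on $P$ nor on $\mathcal C$.*

For trivial $\mathcal C$, one recovers the embedding theorem of [CDI] quoted above.

**4.2. Corollary** *Every countably generated tensor C\*-category with conjugates and irreducible unit admits a full and faithful tensor \*-functor into $\mathrm{Bim}(M)$ for some II₁ factor $M$ with property (T).*

**4.3. Corollary**

a) *Given countably many standard $\lambda$-lattices, there is a II₁ factor $M$ with property (T) such that each of them is the standard invariant of a subfactor $N\subset M$ with $N\cong M$.*

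b) *A set of numbers consists of indices of irreducible subfactors of a single property (T) factor if and only if it is a countable subset of*
$$\{4\cos^2(\pi/k):k\ge3\}\cup[4,\infty).$$

**4.4. Corollary** *A subgroup of $\mathbb R_+^*$ is contained in the fundamental group of some II₁ factor with property (T) if and only if it is countable.*

*Remark* These results prescribe a part of $\mathrm{Bim}(M)$; we do not compute all of it. Nor do we claim that $M$ is a group factor, so the corresponding questions for $L(G)$ are not decided here.

## 5 Free unitaries over an extension

In this section we adjoin free Haar unitaries to $P$ while retaining $\rho$.

Let $A$ be an extension. An element $c\in A(X,Y)$ is *centred* if $\mathrm{Tr}(T^*c)=0$ for all $T\in(X,Y)$. The trace preserving expectation onto the von Neumann algebra of arrows splits every $c$ uniquely into a centred element and an arrow.

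*Definition.* Let $D\subset A$ be a subextension. A unitary $u\in A$ is *free over $D$* if
$$\mathrm{Tr}\big(\rho_{X_1}(u)^{\eta_1}c_1\cdots\rho_{X_r}(u)^{\eta_r}c_r\big)=0\tag{5.1}$$
under the following conditions: $r\ge1$, $\eta_s=\pm1$, $c_s\in D(X_{s+1},X_s)$ with $X_{r+1}=X_1$, and $c_s$ is centred whenever $s<r$ and $\eta_s\ne\eta_{s+1}$.

Such a unitary is also free over every subextension of $D$.

**5.1. Lemma**

a) *All unitaries free over $D$ have the same law over $D$.*

b) *If $u$ is free over $D$ and $a,b\in D$ are unitary, then $u^*$ and $aub$ are free over $D$.*

*Proof* a) The trace of a monomial in $D$ and the coefficients of $u^{\pm1}$ has the form (5.1), with arbitrary $c_s$. At every change of sign, split $c_s$ into a centred element and an arrow $T$. The term in which all these elements are centred vanishes. Every other term contains a product $\rho_Y(u)^{\eta}T\rho_X(u)^{-\eta}=T$, and so is shorter. This computes the trace by induction on $r$.

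b) The claim for $u^*$ is clear. Substituting $aub$ for $u$ alters the $c_s$. At a change of sign, an element $c\in D(X,Y)$ is replaced by $\rho_Y(b)c\rho_X(b)^*$ or by $\rho_Y(a)^*c\rho_X(a)$. By (3.2), these are centred if $c$ is. ∎

**5.2. Lemma** *If $c\in P(X,Y)$ is centred, so is $\rho(c)\in P(XZ,YZ)$.*

*Proof* Let $T\in(XZ,YZ)$. Apply to $T$ the trace preserving expectation onto the image under $\rho$ of the matrices over $P$. The result is $\rho(S)$ for some $S\in P(X,Y)$.

Since $\rho_{XZ}(a)=\rho(\rho_X(a))$ lies in that image, and similarly for $Y$, the element $S$ intertwines $\rho_X$ and $\rho_Y$. Thus $S\in(X,Y)$, and
$$\mathrm{Tr}(T^*\rho(c))=d\,\mathrm{Tr}(S^*c)=0.\qquad∎$$

**5.3. Proposition** *For every countable set $E$ there is an irreducible extension $P_E$, generated by unitaries $u_e$, $e\in E$, whose law is invariant under permutations of $E$. Each $u_e$ is free over the subextension $P_{E\setminus e}$ generated by the others.*

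*Proof* *The algebra.* Choose representatives $X_i$, $i\in I$, of the irreducible objects, with $X_0=\iota$, and write $q_i=q_{X_i}$. The bounded matrices $(c_{ij})$ with $c_{ij}\in P(X_j,X_i)$ form a semifinite factor $\mathbf P$ with trace $\mathrm{Tr}$. The $q_i$ generate a subalgebra $\mathbf D\cong\ell^\infty(I)$ on which $\mathrm{Tr}$ is semifinite. Form the amalgamated free product with respect to the trace preserving expectations,
$$\mathbf A=\mathbf P*_{\mathbf D}\big(\mathbf D\,\bar\otimes\,L(\mathbb F_E)\big),\qquad P_E=q_0\mathbf Aq_0 .$$
The trace extends to $\mathbf A$ through the expectation onto $\mathbf D$.

The columns of $q_i$ are elements $w_{is}\in q_i\mathbf Pq_0$ with $\sum_sw_{is}w_{is}^*=q_i$. The map $y\mapsto(w_{is}^*yw_{jt})_{s,t}$ identifies $q_i\mathbf Aq_j$ with $P_E(X_j,X_i)$.

Put $u_{e,i}=q_i\otimes e$. For any object $X$, choose isometries $v\in(X_i,X)$, with $i$ varying, whose ranges are orthogonal and add up to $q_X$. Define $u_{e,X}=\sum_vvu_{e,i}v^*$. Arrows between the $X_i$ are scalar or zero, so
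$$Tu_{e,X}=u_{e,Y}T,\qquad T\in(X,Y).\tag{5.2}$$
In particular, $u_{e,X}$ does not depend on the choices.

We claim that, for $r\geq1$ and matrices $c_s$ over $P$,
$$\mathrm{Tr}\big(u_{e_1,Y_1}^{\eta_1}c_1\cdots u_{e_r,Y_r}^{\eta_r}c_r\big)=0,\tag{5.3}$$
provided $c_s$ is centred whenever $s<r$, $e_s=e_{s+1}$ and $\eta_s\ne\eta_{s+1}$.

Decomposing the objects and using normality, we may suppose that each $Y_s$ is one of the $X_i$. An element of $P(X_j,X_i)$ is centred exactly when its expectation onto $\mathbf D$ vanishes. Split each $c_s$ accordingly. The scalar parts merge adjacent letters into non-trivial reduced words of $\mathbb F_E$, and (5.3) follows from freeness over $\mathbf D$.

*The homomorphism.* As in Lemma 5.1 a), equations (5.2) and (5.3) compute recursively the trace of any monomial in the $u_{e,i}^{\pm1}$ and the spaces $P(X_j,X_i)$. Make the replacements
$$c\mapsto\rho(c),\qquad u_{e,i}\mapsto u_{e,X_iZ}.$$
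By Lemma 5.2, the same recursion computes the trace of the new monomial, and it ends with $\mathrm{Tr}\,\rho(c)=d\,\mathrm{Tr}\,c$. The replacement therefore multiplies all traces by $d$.

The traces being faithful, it extends to a normal \*-homomorphism $\Phi$ on each finite corner of $\mathbf A$ cut out by a sum of the $q_i$. Define $\rho$ on $P_E$ as the restriction of $\Phi$. Then (3.1) holds. Since $\Phi(w_{is})=\rho(w_{is})$, the map $\Phi$ is $\rho$ applied entrywise. Together with (5.2), this gives $\rho(u_{e,X})=u_{e,XZ}$ for every object $X$.

Set $u_e=u_{e,0}$. By induction, $\rho^k(u_e)=u_{e,Z^{\otimes k}}$. Hence $P$ and the coefficients of the $u_e$ generate $P_E$.

The elements satisfying (3.2) for all arrows form a von Neumann subalgebra. It contains $P$, and it contains the $u_e$ by (5.2). If it contains $a$, it contains the entries of $\rho(a)$, as one sees by applying (3.2) to $1_Z\otimes T$. So it is all of $P_E$, and $P_E$ is an extension.

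*Irreducibility.* It suffices to consider $T\in q_i\mathbf Aq_j$ intertwining the two actions of $P$. Its expectation onto $\mathbf P$ is an arrow, which we subtract. The remainder lies in $q_i(L^2(\mathbf A)\ominus L^2(\mathbf P))q_j$. This space is a direct sum of spaces
$$q_iL^2(\mathbf P)q_l\otimes K\otimes q_mL^2(\mathbf P)q_j,$$
where $P$ acts on the left on the first factor and on the right on the last. A central vector here is a Hilbert–Schmidt intertwiner between normal representations of $P$. It is zero because $P$ is diffuse.

*Freeness.* Invariance under permutations follows from (5.3). Finally, $\mathbf A$ is the free product over $\mathbf D$ of the algebra constructed from $E\setminus e$ with $\mathbf D\,\bar\otimes\,L(\mathbb Z)$. The proof of (5.3) therefore also gives (5.1) for $u_e$ over $P_{E\setminus e}$. ∎

## 6 A triangle complex

The complex of this section has two kinds of cells. The first kind will give property (T), and the second will carry the equations. Fix an integer $J\ge1$ and a prime $p>2\cdot3^{5J+5}$.

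*6.1. The graph and its cells.* Let $\Theta_0$ be the incidence graph of the projective plane of order 3. It is connected, bipartite and 4-regular, with 52 edges and girth 6. Its adjacency eigenvalues are $\pm4$ and $\pm\sqrt3$. Orient its edges from points to lines, and regard them as distinct elements of $\mathbb F_p$.

Let $\Xi$ be the graph obtained by replacing each edge $e$ with $p$ parallel edges $(e,a)$, $a\in\mathbb F_p$. We map the following graphs into $\Xi$.

- *Flat cells.* For $(\alpha,\beta)\in\mathbb F_p^2$, take the copy of $\Theta_0$ with edges $(e,\alpha+\beta e)$. Two edges of $\Xi$ lying over distinct edges of $\Theta_0$ belong to exactly one flat cell.
- *Hexagons.* For $1\le j\le J$, put $t_{j,0}=0$ and $t_{j,i}=3^{5j+i}$ for $1\le i\le5$. For every edge $\varepsilon=(e,a)$ and every $j$, take the closed path
$$\varepsilon_0\,\varepsilon_1^{-1}\varepsilon_2\,\varepsilon_3^{-1}\varepsilon_4\,\varepsilon_5^{-1},\qquad\varepsilon_i=(e,a+t_{j,i}).$$
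We call $j$ its *type* and $\varepsilon_0=\varepsilon$ its *marked edge*.

Attach a cone to $\Xi$ along each cell, and make all triangles equilateral. Call the resulting complex $\mathcal K$. Let $\mathcal K_0$ be the subcomplex in which only the flat cells are coned off, and put
$$\Lambda=\pi_1(\mathcal K_0),\qquad B=\pi_1(\mathcal K).$$

**6.1. Proposition** *The group $\Lambda$ has property (T).*

The proof is in the appendix.

**6.2. Lemma** *The universal cover $\widetilde{\mathcal K}$ is CAT(0), and every lift of a cell is embedded in it.*

*Proof* The link of a cone point is $\Theta_0$ or a hexagon.

The link of a vertex $v$ of $\Xi$ is bipartite. One class consists of the edges of $\Xi$ at $v$. The other consists of the occurrences of $v$ in cells, each joined to the edges of the cell at that occurrence. These edges are distinct. So it suffices to show that two occurrences never have two edges in common.

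Two flat cells have at most one common edge. The two edges at a corner of a hexagon are parallel, whereas a flat cell contains no parallel edges. Finally, the absolute differences between cyclically consecutive $t_{j,i}$ are
$$3^{5j+1},\quad 2\cdot3^{5j+1},\ \dots,\ 2\cdot3^{5j+4},\quad 3^{5j+5}.$$
As $j$ varies, these are distinct positive integers less than $p/2$. Hence the two edges at a corner of a hexagon determine the type, the position of the corner, and then $a$. The condition of subsect. 2.4 is therefore satisfied.

In $\widetilde{\mathcal K}$, the straight segments from a cone point to the points of its cell are distinct geodesics. By uniqueness of geodesics, their endpoints are distinct. ∎

*6.2. Removing a cell.* From now on, a *cell* means a lifted cell in the preimage $\widetilde\Xi$ of $\Xi$. Cells correspond to the cone points of $\widetilde{\mathcal K}$, and $B$ permutes them, preserving types and marked edges.

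Let $\Sigma$ be a finite set of cells and $\Theta\in\Sigma$. An edge of $\Theta$ is *shared* if it belongs to another member of $\Sigma$. A spanning tree of $\Theta$ is *$\Sigma$-admissible* if it contains all shared edges and, when $\Theta$ is a hexagon, the marked edge.

Fix a vertex $o$ of $\widetilde\Xi$.

**6.3. Lemma** *Let $\Theta\in\Sigma$ be a cell whose cone point is at maximal distance from $o$. Then $\Theta$ has a $\Sigma$-admissible tree.*

*Proof* Let $c$ be the cone point of $\Theta$, and identify its link with $\Theta$. Let $\omega\in\Theta$ be the direction of the geodesic from $c$ to $o$.

Suppose that $\varepsilon$ is shared with a cell with cone point $c'$. The two altitudes from $c$ and $c'$ to the midpoint of $\varepsilon$ form a local geodesic, hence the geodesic from $c$ to $c'$. Since $\mathrm{dist}(o,c')\le\mathrm{dist}(o,c)$, we have $\angle_c(o,c')<\pi/2$. So the midpoint of $\varepsilon$ is at distance less than $\pi/2$ from $\omega$ in the link.

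All shared edges thus lie in the ball of radius $2\pi/3$ about $\omega$. This ball is a tree, because injective loops have length at least $2\pi$. Hence the shared edges extend to a spanning tree.

In a hexagon, an open arc of length $\pi$ contains at most three midpoints. At most four of its six edges are therefore shared or marked, and they too extend to a spanning tree. ∎

## 7 An invariant field of unitaries

We now assume that $P$ is generated by three unitaries $w_1,w_2,w_3$ and that $n=3$. Sect. 8 will show that this is no restriction.

*7.1. The equations.* For a unitary $U$ in any extension, let $x_1(U),\dots,x_J(U)$ be the following list of $J=22$ unitaries:
$$U;\qquad w_1,\ w_2,\ w_3;\qquad \exp\big(i\,\mathrm{Re}\,\rho(U)_{st}\big),\ \ \exp\big(i\,\mathrm{Im}\,\rho(U)_{st}\big),\quad 1\le s,t\le3.\tag{7.1}$$
They lie in the subextension generated by $U$. The exponents have norm at most 1. Hence a von Neumann algebra containing all the $x_j(U)$ contains $U$, $P$ and the entries of $\rho(U)$.

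Take the complex of Sect. 6 for this $J$, and let $E$ be the set of positively oriented edges of $\widetilde\Xi$. A *field* is a family of unitaries $(U_\varepsilon)_{\varepsilon\in E}$ in an extension. We put $U_{\varepsilon^{-1}}=U_\varepsilon^*$, and write $U(\gamma)$ for the ordered product along a path $\gamma$.

A field *satisfies* a flat cell if $U(\gamma)=1$ for every closed path $\gamma$ in that cell. It *satisfies* a hexagon $\gamma$ of type $j$, with marked edge $\varepsilon_0$, if
$$U(\gamma)=x_j(U_{\varepsilon_0}).\tag{7.2}$$

*7.2. Substitutions.* Let $\mathsf T$ be a spanning tree of a cell $\Theta$, containing the marked edge if there is one. Given a field $U$, there is a unique field $S_{\Theta,\mathsf T}U$ which satisfies $\Theta$ and agrees with $U$ outside $\Theta\setminus\mathsf T$.

Its new values are given by fixed formulas in the values of $U$ on $\mathsf T$. These formulas commute with isomorphisms of extensions, so $S_{\Theta,\mathsf T}$ acts on laws.

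**7.1. Lemma** *There is a unique family of laws $\mu_\Sigma$, indexed by the finite sets of cells, such that $\mu_\emptyset$ is the law of the field $(u_\varepsilon)$ in $P_E$ and*
$$\mu_\Sigma=S_{\Theta,\mathsf T}\,\mu_{\Sigma\setminus\Theta}\tag{7.3}$$
*whenever $\mathsf T$ is a $\Sigma$-admissible tree of $\Theta\in\Sigma$. The law $\mu_\Sigma$ is realized by a field in $P_E$ satisfying every cell of $\Sigma$.*

*Proof* We use induction on $|\Sigma|$. By Lemma 6.3, a pair $(\Theta,\mathsf T)$ as in (7.3) exists. The substitution changes only unshared edges, so the other cells remain satisfied. It remains to show that the right hand side of (7.3) does not depend on the pair.

*Changing the tree.* By induction, $\mu_{\Sigma\setminus\Theta}$ is the law of a field $U$ obtained from $(u_\varepsilon)$ by substitutions along cells of $\Sigma\setminus\Theta$. These substitutions neither read nor change an unshared edge $\varepsilon$ of $\Theta$. For such an edge, $U_\varepsilon=u_\varepsilon$, and all other values of $U$ lie in $P_{E\setminus\varepsilon}$.

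Any two admissible trees are connected through admissible trees by exchanges of a single edge. So suppose that $\mathsf T'=(\mathsf T\setminus\varepsilon)\cup\varepsilon'$. The edges $\varepsilon$ and $\varepsilon'$ are neither shared nor marked. Let $D$ be the subextension generated by the values of $U$ outside $\Theta$ and on $\mathsf T\cap\mathsf T'$. Both $u_\varepsilon$ and $u_{\varepsilon'}$ are free over $D$.

Put $V=S_{\Theta,\mathsf T}U$ and $V'=S_{\Theta,\mathsf T'}U$. The cycle in $\mathsf T\cup\varepsilon'$ passes once through $\varepsilon$. Its equation gives
$$V_{\varepsilon'}=a\,u_\varepsilon^{\pm1}\,b$$
with unitaries $a,b\in D$. For a hexagon we use here that the marked edge lies in $\mathsf T\cap\mathsf T'$, so that the right hand side of (7.2) belongs to $D$.

By Lemma 5.1, $V_{\varepsilon'}$ and $V'_{\varepsilon'}=u_{\varepsilon'}$ have the same law over $D$. The fields $V$ and $V'$ agree outside $\Theta$ and on $\mathsf T\cap\mathsf T'$. Both satisfy $\Theta$, so each is obtained from these common values and its value at $\varepsilon'$ by the same formulas. Hence they have the same law.

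*Changing the cell.* Let $\Theta\ne\Theta'$ have $\Sigma$-admissible trees $\mathsf T$ and $\mathsf T'$. No edge of $\Theta\setminus\mathsf T$ lies in $\Theta'$, and no edge of $\Theta'\setminus\mathsf T'$ lies in $\Theta$. The two substitutions therefore commute. Each tree stays admissible when the other cell is removed. By induction,
$$S_{\Theta,\mathsf T}\,\mu_{\Sigma\setminus\Theta}=S_{\Theta,\mathsf T}S_{\Theta',\mathsf T'}\,\mu_{\Sigma\setminus\{\Theta,\Theta'\}}=S_{\Theta',\mathsf T'}\,\mu_{\Sigma\setminus\Theta'}.\qquad∎$$

**7.2. Theorem** *There is an irreducible extension $A$ generated by a field $U$ that satisfies every cell. The group $B$ acts on $A$ by automorphisms of the extension, with $b(U_\varepsilon)=U_{b\varepsilon}$.*

*Proof* Let $E_0\subset E$ be finite. Let $\Sigma_0$ be the set of cells whose cone points lie within distance $r$ of $o$. Choose $r$ so large that $\Sigma_0$ contains every cell having an edge in $E_0$. The complex is locally finite, so this is possible and $\Sigma_0$ is finite.

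If $\Sigma\supsetneq\Sigma_0$ is finite, a farthest cell of $\Sigma$ is not in $\Sigma_0$. By Lemma 6.3 and (7.3), removing it does not change the restriction of $\mu_\Sigma$ to $E_0$. Thus this restriction is the same for all finite $\Sigma\supset\Sigma_0$.

These restrictions form a consistent family of laws as $E_0$ increases. Each is realized in $P_E$, and hence generates an irreducible extension. Let $A$ be the tracial inductive limit of these extensions, and let $U$ be the resulting field. Then $A$ is irreducible. The equations of a cell involve finitely many edges and hold under $\mu_\Sigma$ whenever $\Sigma$ contains that cell. So $U$ satisfies every cell.

The law $\mu_\emptyset$ is invariant under permutations of $E$. By the uniqueness in Lemma 7.1, translation by $b\in B$ carries $\mu_\Sigma$ to $\mu_{b\Sigma}$. The limit law is therefore $B$-invariant, which gives the action. ∎

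## 8 Generation by a Kazhdan group

*8.1. The crossed product.* Let $A$ be as in Theorem 7.2, let $\Gamma$ be the image of $B$ in its automorphism group, and put $M=A\rtimes\Gamma$. For $b\in B$, write $\lambda_b$ for the unitary corresponding to its image. By Proposition 3.1, $M$ is a II₁ factor whose induction functor is full and faithful.

**8.1. Theorem** *The factor $M$ is generated by a unitary representation of $\Lambda$.*

*Proof* Choose a spanning tree of $\Xi$ with root $v_0$, and lift it to $\widetilde\Xi$. This selects a lift $\tilde v$ of each vertex $v$. For an edge $\varepsilon$ of $\Xi$ from $v$ to $w$, let $\tilde\varepsilon$ be its lift starting at $\tilde v$. It ends at $b_\varepsilon\tilde w$ for a unique $b_\varepsilon\in B$. The elements $b_\varepsilon$ generate $B$, and $b_\varepsilon=1$ on the tree. Define
$$W_\varepsilon=U_{\tilde\varepsilon}\,\lambda_{b_\varepsilon},\qquad W_{\varepsilon^{-1}}=W_\varepsilon^*.$$

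Let $\gamma$ be a closed path at $v$, whose lift $\tilde\gamma$ runs from $\tilde v$ to $b\tilde v$. By covariance, $W(\gamma)=U(\tilde\gamma)\lambda_b$. Closed paths in cells have closed lifts. So $W$ is trivial on closed paths in flat cells, and its values on the loops at $v_0$ define a representation of $\Lambda$. Let $N$ be the von Neumann algebra it generates. We show that $N=M$.

Let $t_v$ be the value of $W$ on the tree path from $v_0$ to $v$. For an edge $\varepsilon$ from $v$ to $w$, the hexagons with marked edge $\varepsilon$ give
$$t_v\,x_j(U_{\tilde\varepsilon})\,t_v^*\in N,\qquad 1\le j\le J.\tag{8.1}$$

If $\varepsilon$ is in the tree, then $t_w=t_vU_{\tilde\varepsilon}$. The first term of (7.1) thus shows that
$$t_wt_v^*=t_vU_{\tilde\varepsilon}t_v^*\in N.$$
Since $t_{v_0}=1$, all the $t_v$ lie in $N$.

For any edge $\varepsilon$ from $v$ to $w$, the element $t_vW_\varepsilon t_w^*$ lies in $N$. Hence $N$ is exactly the algebra generated by the $W_\varepsilon$.

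By (8.1), $N$ also contains every $x_j(U_{\tilde\varepsilon})$. So it contains $P$, the unitaries $U_{\tilde\varepsilon}$ and the entries of $\rho(U_{\tilde\varepsilon})$. It follows that $N$ contains $\lambda_{b_\varepsilon}=U_{\tilde\varepsilon}^*W_\varepsilon$, hence all $\lambda_b$, and hence the whole field $U$.

Finally, the matrices $\rho(W_\varepsilon)=\rho(U_{\tilde\varepsilon})\lambda_{b_\varepsilon}$ have entries in $N$. Therefore $\rho(N)\subset M_n(N)$, and $N$ contains all coefficients of the field. Thus $N\supset A$, and $N=M$. ∎

*8.2. Proofs of the main results.*

*Proof of Theorem 4.1.* Let $\mathcal R$ be the hyperfinite II₁ factor. The functor $X\mapsto X\otimes L^2(\mathcal R)$ is full and faithful, and it preserves tensor products and dimensions. We may therefore replace $P$ with $P\,\bar\otimes\,\mathcal R$. This has two advantages.

First, $P\,\bar\otimes\,\mathcal R$ is generated by three unitaries. Let $(y_m)$ be selfadjoint contractions generating $P$, and let $(f_m)$ be non-zero orthogonal projections in $\mathcal R$. Put $h=\sum_my_m\otimes f_m$. The algebra generated by $\mathcal R$ and $e^{ih}$ contains each $y_m\otimes f_m$, hence each $y_m\otimes1$. And $\mathcal R$ itself is generated by two unitaries.

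Second, since $\mathcal R$ is isomorphic to its corners, there is now an invertible bimodule $\theta$ of right dimension $1/2$. List the irreducibles $X_1,X_2,\dots$ of $\mathcal C$, and choose integers $k_m\geq1$ with
$$\sum_m2^{-k_m}\dim(X_m)_P\le1.$$
Set
$$Z=\bar\theta\ \oplus\ \bigoplus_m X_m\otimes\theta^{\otimes k_m}.$$
The right dimension of $Z$ is at most 3, so we may take $n=3$. Each tensor power of $Z$ is a countable direct sum of finite index bimodules, hence of irreducibles. Moreover, $X_m$ is a summand of $Z^{\otimes(k_m+1)}$. The assumptions of subsect. 2.1 and Sect. 7 are thus fulfilled.

By Theorem 8.1, Proposition 6.1 and subsect. 2.2, the resulting factor $M$ has property (T). The group $\Lambda$ depends only on $J=22$ and the choice of $p$, which proves c).

Extend the induction functor to finite direct sums of objects, and restrict it to $\mathcal C$. By Proposition 3.1, it is a full and faithful tensor \*-functor preserving right dimensions. It carries solutions of the conjugate equations to solutions, so it takes values in $\mathrm{Bim}(M)$ and preserves conjugates. The left dimension of a bimodule is the right dimension of its conjugate, so it is preserved too. This proves a) and b). ∎

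*Proof of Corollary 4.2.* Apply Theorem 4.1 to a realization over $L(\mathbb F_\infty)$, as in subsect. 2.3. ∎

*Proof of Corollary 4.3.* a) Let $P=L(\mathbb F_\infty)$. By subsect. 2.3, the given lattices are the standard invariants of extremal inclusions $\sigma_m(P)\subset P$, where the $\sigma_m$ are unital endomorphisms. Let $Y_m$ be $L^2(P)$ with left action $\sigma_m$. Apply Theorem 4.1 to the category generated by the $Y_m$ and their conjugates.

As a right module, $\mathrm{Ind}(Y_m)$ is $L^2(M)$. Its left action is therefore an endomorphism $\tilde\sigma_m$ of $M$. The index and extremality of $\tilde\sigma_m(M)\subset M$ are read off from the left and right dimensions of $\mathrm{Ind}(Y_m)$ and its summands, so they are unchanged.

The standard invariant is determined by the arrows between alternating tensor products of the bimodule and its conjugate, together with their tensor products and the standard solutions of the conjugate equations. All of these are preserved by $\mathrm{Ind}$.

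b) For sufficiency, apply a) to the Temperley–Lieb–Jones lattices of the given indices. Their first relative commutants are trivial. Necessity follows from the theorems of Jones [Jo] and of Pimsner and Popa [PP]. ∎

*Proof of Corollary 4.4.* Let $H\subset\mathbb R_+^*$ be countable. For each $t\in H$, choose an invertible $\mathcal R$-bimodule of right dimension $t$. Apply Theorem 4.1 to the category these bimodules generate. Their images are invertible $M$-bimodules of the same right dimensions, so $M\cong M^t$ for $t\in H$. The converse is the countability theorem of [Co, CJ]. ∎

## 9 Appendix

Here we prove the spectral estimate used in Sect. 6.

*Proof of Proposition 6.1.* Let $\pi$ be a unitary representation of $\Lambda$ on $H$. Using a spanning tree of $\Xi$, associate a unitary $\pi(\varepsilon)$ to each edge, taken in either direction. These unitaries are trivial on the tree, they generate $\pi(\Lambda)$, and their product along a closed path in a flat cell is 1.

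For a function $\xi$ from the vertices of $\Xi$ to $H$, and a directed edge $\varepsilon$ from $v$ to $w$, put $\nabla_\varepsilon\xi=\xi(v)-\pi(\varepsilon)\xi(w)$. Define
$$(\Delta\xi)(v)=\frac1{4p}\sum_{\varepsilon\text{ from }v}\nabla_\varepsilon\xi .$$
Summing over all directed edges, we have
$$\langle\Delta\xi,\xi\rangle=\frac1{8p}\sum_\varepsilon\|\nabla_\varepsilon\xi\|^2.\tag{9.1}$$

For a flat cell $\Theta$, define $\Delta_\Theta$ in the same way, averaging over the four edges of $\Theta$ at $v$. By flatness, $\Delta_\Theta$ is unitarily equivalent to the normalized Laplacian of $\Theta_0$ tensored with $1_H$. Hence
$$\|\Delta_\Theta\xi\|^2\ge\Big(1-\frac{\sqrt3}4\Big)\langle\Delta_\Theta\xi,\xi\rangle.\tag{9.2}$$

Choose $\Theta$ uniformly among the $p^2$ flat cells. Its four edges at $v$ are pairwise independent, and each is uniform in its class of parallel edges. So the mean of $\Delta_\Theta$ is $\Delta$, and the variance of $(\Delta_\Theta\xi)(v)$ is at most
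$$\frac1{16p}\sum_{\varepsilon\text{ from }v}\|\nabla_\varepsilon\xi\|^2 .$$
Summing over $v$ and using (9.1) gives
$$\mathbb E\,\|\Delta_\Theta\xi\|^2\le\|\Delta\xi\|^2+\tfrac12\langle\Delta\xi,\xi\rangle .$$
Together with (9.2), this yields
$$\Delta^2\ge\frac{2-\sqrt3}{4}\,\Delta .$$

By (9.1), the kernel of $\Delta$ consists of the constant functions with $\Lambda$-invariant value. If $\pi$ has no non-zero invariant vector, then $\Delta\ge(2-\sqrt3)/4$. Applying (9.1) to constant functions shows that $\pi$ has no almost invariant vectors. ∎
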